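\documentclass[a4paper, 11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm, mathrsfs, hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[lemma]{Definition}
\newtheorem{setup}[lemma]{Setup}
\newtheorem{notat}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\mfp}{\mathfrak{p}}
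\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\mfQ}{\mathfrak{Q}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\coker}{\operatorname{coker}}

\title{\sffamily\bfseries The $3$-class groups of non-Galois cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The heuristics of Cohen and Martinet make no prediction for the $3$-part of the class group of a cubic field. We determine its distribution, unconditionally, for all totally real cubic fields and for all complex cubic fields that are not pure, with fields ordered by the product of their ramified primes. For $100\%$ of these fields, the $3$-rank is the number of totally ramified primes minus the unit rank. The group $3\Cl(K)[3^\infty]$ follows the Cohen--Lenstra law for that unit rank.

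Results of this kind were previously known for cyclic extensions of prime degree over a fixed field. In our family the quadratic resolvent grows with the cubic field, and the R\'edei matrix has a kernel of unbounded dimension. We present the class group by a matrix of arithmetic Milnor numbers, and we prove that multilinear character sums in these numbers cancel for almost all resolvents.
\end{abstract}

\section{Introduction}
Given a number field $K$, take $\rad(K)$ to be the product of the rational primes that ramify in $K$. If $K$ is cubic, take $t(K)$ to be the number of primes that are totally ramified. A cubic field is called \emph{pure} if it is generated by the cube root of an integer, or equivalently if its quadratic resolvent is $\Q(\sqrt{-3})$. This paper concerns the Sylow $3$-subgroup of the class group in the following two families.

\begin{mydef}
Given $u \in \{1,2\}$ and $H > 0$, define $\sF_u(H)$ to be the set of isomorphism classes of cubic fields $K$ that have unit rank $u$, are not pure, and satisfy $\rad(K) \le H$.
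\end{mydef}

Pure fields are complex, so $\sF_2(H)$ contains every totally real cubic field with $\rad(K) \le H$. Ordering by $\rad$ was proposed for class group statistics by Bartel and Lenstra \cite{BL}, following work of Wood \cite{Wood10}. The size of these families was found by Shankar and Thorne.

\begin{theorem}[\cite{ST}]
\label{thm:ST}
For $u \in \{1, 2\}$, there is $C_u > 0$ such that $\#\sF_u(H) \sim C_u H \log H$.
\end{theorem}

Only $O(H)$ of these fields are cyclic, so they will play no role.

\subsection{Primes dividing the degree}
The heuristics of Cohen--Lenstra \cite{CL} and Cohen--Martinet \cite{CM} exclude the prime $3$ for cubic fields, as do recent refinements such as \cite{SW}. The reason is that every totally ramified prime gives an ideal class of order dividing $3$.

For cyclic fields of prime degree $\ell$, Gerth \cite{Ger87a} proposed that the $\ell$-class group becomes random once this contribution is removed. Fouvry and Kl\"uners \cite{FK} confirmed his prediction for the $4$-rank of quadratic fields. The full distribution was found by Smith \cite{Smi17} for imaginary quadratic fields and by Koymans and Pagano \cite{KP} for odd $\ell$ under GRH. Smith \cite{Smi22} then gave an unconditional treatment of cyclic extensions of degree $\ell$ over a fixed number field not containing $\mu_{2\ell}$.

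Much less has been proved for non-Galois cubic fields. Gerth gave a formula for the $3$-rank \cite{Ger76} and computed densities of $3$-ranks in certain special families \cite{Ger87b}. McGown and Tucker \cite{MT} found the distribution of the genus number. To our knowledge, the distribution of the $9$-rank was not known under any ordering. The theorems for cyclic extensions do not apply to the Galois closure: extensions that are dihedral over $\Q$ have density zero among the cyclic cubic extensions of a quadratic field, and any one resolvent accounts for $0\%$ of $\sF_u(H)$.

\subsection{Our results}
A finite abelian $3$-group $B$ is determined by its rank together with the group $3B$. Our main theorem describes both.

\begin{theorem}
\label{thm:main}
Fix $u \in \{1, 2\}$. As $H \to \infty$, we have
\begin{equation}
\label{eq:rank}
\dim_{\FF_3} \Cl(K)[3] = t(K) - u
\end{equation}
for $100\%$ of the fields $K$ in $\sF_u(H)$. Furthermore, for every finite abelian $3$-group $A$,
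\[
\lim_{H \to \infty} \frac{\#\{K \in \sF_u(H) \,:\, 3\Cl(K)[3^\infty] \cong A\}}{\#\sF_u(H)} = P_u(A), \quad\text{where}\quad P_u(A) = \frac{\prod_{i > u} (1 - 3^{-i})}{|A|^u \cdot |\Aut A|}.
\]
\end{theorem}

\begin{corollary}
The class group has no element of order $9$ for a proportion $\prod_{i \ge 3}(1 - 3^{-i}) \approx 94.52\%$ of totally real cubic fields, and for a proportion $\prod_{i \ge 2}(1 - 3^{-i}) \approx 84.02\%$ of the complex cubic fields that are not pure.
\end{corollary}

\begin{corollary}
For $100\%$ of the fields $K$ in $\sF_u(H)$, the group $\Cl(K)[3]$ is generated by the totally ramified primes, and every unit of $K$ is a rational multiple of a cube in $K$.
\end{corollary}

\begin{proof}
The totally ramified primes define a map $\FF_3^{t(K)} \to \Cl(K)[3]$. If $\prod \mfp^{a_p} = (\alpha)$, then $\alpha^3/\prod p^{a_p}$ is a unit. As $K$ is not pure, this embeds the kernel of the map in the units modulo cubes, a space of dimension $u$. When \eqref{eq:rank} holds, both maps must be surjective.
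\end{proof}

We do not treat pure cubic fields, since our argument uses that the resolvent does not contain $\mu_3$. We also do not treat the ordering by discriminant. In that ordering a positive proportion of fields have $t(K) = 0$, and their $3$-rank is one less than that of the resolvent \cite{Ger76}. So that problem is tied to the Cohen--Lenstra conjecture for quadratic fields at the prime $3$.

\subsection{Milnor numbers and multilinear sums}
As in Smith's work \cite{Smi17, Smi22}, we divide the family into product spaces of primes, called grids, and we compare the fields at the vertices of a cube by means of a governing extension. We organize the algebra using Koch's presentations of Galois groups \cite{Koch} and the arithmetic Milnor numbers of Morishita \cite{Mor}. A single presentation serves an entire grid. Each class group is then given by a matrix whose entries, to any fixed precision, are sums of terms that involve boundedly many of the varying primes.

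The first layer of this matrix is a R\'edei matrix, and its kernel typically has dimension near $\frac12 \log\log H$. The next pairing is therefore defined on spaces of growing dimension. Koymans and Smith \cite{KS} met the same difficulty for $3$-Selmer groups of cubic twists, and they resolved it with a trilinear large sieve for generalized R\'edei symbols. We use their strategy: remove unknown coefficients with Cauchy--Schwarz, find cancellation from commutators of inertia, and finish with the estimates of Lemke Oliver and Smith \cite{LOS}. We need this in arbitrarily many variables and over a moving base field.

We define the Milnor numbers in Section \ref{sec:Milnor} and relate them to class groups in Section \ref{sec:class}. Section \ref{sec:grids} divides $\sF_u(H)$ into grids, Section \ref{sec:sums} proves the multilinear estimate, and Section \ref{sec:final} proves Theorem \ref{thm:main}.

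\section{Milnor numbers over a quadratic field}
\label{sec:Milnor}

\begin{notat}
Fix a quadratic field $F \ne \Q(\sqrt{-3})$ of discriminant $d$, and take $F^* = \Q(\sqrt{-3d})$. Put $u = 2$ if $d > 0$ and $u = 1$ otherwise, and take $r$ to be the $3$-rank of $\Cl(F)$. Unless we say otherwise, a \emph{character} is a continuous homomorphism $G_F \to \FF_3$. An element of a group with an action of $\Gal(F/\Q)$ is \emph{even} if it is fixed and \emph{odd} if it is inverted.

Take $V$ to be the group of $\alpha \in F^\times/F^{\times 3}$ that generate the cube of an ideal. It has dimension $r + u - 1$. All elements of $V$ and of $\Cl(F)/3$ are odd. Writing $U_\mfp$ for the local units at $\mfp$, class field theory gives an exact sequence
\begin{equation}
\label{eq:CFT}
0 \to \Hom(\Cl(F), \FF_3) \to \Hom(G_F, \FF_3) \to \bigoplus_\mfp \Hom(U_\mfp, \FF_3) \to \Hom(V, \FF_3).
\end{equation}

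Call a rational prime $p$ \emph{admissible} if $p \nmid 3d$ and $p$ splits in $F^*$. Such a prime is either $1$ mod $3$ and split in $F$, or $2$ mod $3$ and inert in $F$. From now on, the words \emph{split} and \emph{inert} refer to $F$. For $p \ne 3$, there is a nonzero odd homomorphism $c_p: \prod_{\mfp \mid p} U_\mfp \to \FF_3$ exactly when $p$ is admissible, and it is then unique up to sign. It kills $\alpha \in V$ exactly when $\alpha$ is a cube at the primes over $p$. We choose the signs so that $c_p|_V$ is determined by its kernel.
\end{notat}

\begin{remark}
\label{rmk:h}
Since $\mu_3 \not\subseteq F$, we may fix $h \in G_F$ that inverts $\mu_3$ and acts trivially on every Galois $3$-extension $F'$ of $F$. Conjugation by $h$ inverts the Galois group of any extension of $F'(\mu_3)$ generated by cube roots of elements of $F'$. In particular, Galois $3$-extensions of $F$ are linearly disjoint from $F(\mu_3, \sqrt[3]{V})$ over $F$.
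\end{remark}

\subsection{A presentation}
\begin{setup}
\label{setup}
Fix an odd homomorphism $c_3: \prod_{\mfp \mid 3} U_\mfp \to \FF_3$, possibly zero. Fix a finite set $S_0$ that consists of admissible primes, together with $3$ if $c_3 \ne 0$. We assume:
\begin{enumerate}
\item[(S1)] no nontrivial element of $V$ is killed by all $c_p$ with $p \in S_0 \setminus \{3\}$;
\item[(S2)] the primes over $S_0$ generate $\Cl(F)/3$.
\end{enumerate}
Fix a finite set $\sP$ of admissible primes disjoint from $S_0$, and put $\Sigma = S_0 \cup \sP$.

For $\mfp$ over $p \in \Sigma$, take $D_\mfp \cong \Z/3 \times \Z_3$ to be the quotient of $G_{F_\mfp}$ corresponding to the pro-$3$ completion of $F_\mfp^\times/\ker(c_p|_{U_\mfp})$. For $S_0 \subseteq S \subseteq \Sigma$, take $G_S$ to be the maximal pro-$3$ quotient of $G_F$ that is unramified outside $S$ and in which $G_{F_\mfp}$ factors through $D_\mfp$ for each $\mfp$ over $S$. Put $G = G_\Sigma$.

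The field cut out by $G$ is Galois over $\Q$. Fix an involution $\tau$ in its Galois group, and let it act on $G$ by conjugation. All such involutions are conjugate. For $\mfp$ over $p \in \Sigma$, choose a decomposition group over $\mfp$. Take $\sigma_\mfp, \phi_\mfp \in G$ to be the images of a generator of inertia and of a Frobenius element in $D_\mfp$. We make these choices as follows.
\begin{itemize}
\item If $p$ is not split, we choose the decomposition group over $\Q$ to contain $\tau$. Then $\sigma_\mfp$ is odd, and we take $\phi_\mfp$ to be even.
\item If $p = \mfp\overline{\mfp}$ is split, we take $\sigma_{\overline{\mfp}} = \tau(\sigma_\mfp)$ and $\phi_{\overline{\mfp}} = \tau(\phi_\mfp)$.
\end{itemize}
For each $p$, we single out one $\mfp$ over $p$ and write $\sigma_p, \phi_p$ for its elements. We normalize so that $c_p(\sigma_p) = 1$.
\end{setup}

In a pro-$3$ group with an involution $\tau$, any $g$ factors as $g^+g^-$, where $g^- = (\tau(g)^{-1}g)^{1/2}$ is odd and $g^+$ is even. The elements $g^\pm$ generate the same closed subgroup as $g$ and $\tau(g)$. For $p \in \sP$, put $g_p = \sigma_p^-$. If $p$ is split, also put $g_p' = \sigma_p^+$.

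\begin{proposition}
\label{prop:presentation}
There is a set $\cG_0$ of even and odd elements of $G$ with the following properties. For $S_0 \subseteq S \subseteq \Sigma$, write $\cG_S$ for the set consisting of $\cG_0$ and the $g_p, g'_p$ with $p \in S \setminus S_0$.
\begin{enumerate}
\item[(1)] The set $\cG_S$ minimally generates $G_S$. If $S$ has $t$ elements, of which $t_+$ are split, then $\cG_S$ has $t_+$ even elements and $t - u + 1$ odd elements.
\item[(2)] For $p \in \sP$, take $y_p$ to be the character of $G$ that is $1$ on $g_p$ and $0$ on the rest of $\cG_\Sigma$. If $c_p|_V = c_{p'}|_V$, then $y_p - y_{p'}$ is unramified outside $p$ and $p'$.
\item[(3)] Take $\fF$ to be the free pro-$3$ group on $\cG_\Sigma$. For any lifts of the $\sigma_\mfp$ and $\phi_\mfp$ to $\fF$, the kernel of $\fF \to G$ is the closed normal subgroup generated by the $\sigma_\mfp^3$ and $[\sigma_\mfp, \phi_\mfp]$ for $\mfp$ over $\Sigma$.
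\end{enumerate}
\end{proposition}

\begin{proof}
By (S1) and \eqref{eq:CFT}, we may prescribe the ramification of a character arbitrarily away from $S_0 \setminus \{3\}$, subject to it being finitely supported. So a minimal generating set for $G_S$ is obtained by adding the $\sigma_\mfp$ over $S \setminus S_0$ to lifts of minimal generators of $G_{S_0}$. We also get an exact sequence
\[
0 \to \Hom(\Cl(F), \FF_3) \to \Hom(G_S, \FF_3) \to \bigoplus_{\mfp \text{ over } S} \FF_3 \to \Hom(V, \FF_3) \to 0.
\]
The direct sum has even part of dimension $t_+$ and odd part of dimension $t$. This gives the counts in (1).

We form $\cG_0$ from two kinds of elements. First, we choose some of the $\sigma_p^{\pm}$ with $p \in S_0$, so that they give a basis for the kernel of the map from the Frattini quotient of $G_{S_0}$ to $\Cl(F)/3$. Second, we add odd elements that give a basis of $\Cl(F)/3$. If $c_p|_V = c_{p'}|_V$ with $p \ne p'$, there is an odd character with ramification $c_p$ at $p$, ramification $-c_{p'}$ at $p'$, and none elsewhere. After adding an unramified character, it vanishes on $\cG_0$. It then equals $y_p - y_{p'}$, giving (2).

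Suppose (3) fails. The group with the stated presentation then has a quotient $G'$ that is a central extension of $G$ by $\FF_3$. This extension is not split, as $\cG_\Sigma$ is minimal. Each map $D_\mfp \to G$ lifts to $G'$, and there are unramified local lifts outside $\Sigma$. The group $H^2(G_F, \FF_3)$ injects into the sum of its localizations, as one sees by restricting to $F(\mu_3)$. So $G_F \to G$ lifts to $G'$.

At each place, this global lift differs from the local lift by a character. After twisting by a global character, these differences are unramified away from $S_0 \setminus \{3\}$. At a prime $\mfp$ over $S_0 \setminus \{3\}$, every local character factors through $D_\mfp$. So the twisted lift factors through $G$ and splits the extension, a contradiction.
\end{proof}

We let $\tau$ act on $\fF$ by fixing the even generators and inverting the odd ones. We fix lifts of the $\sigma_\mfp, \phi_\mfp$ to $\fF$ that have the same behavior under $\tau$ as in Setup \ref{setup}, and we keep their names. For $p \in \sP$, the lift of $\sigma_p$ is $g_p$ if $p$ is inert and $g'_pg_p$ if $p$ is split.

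\begin{mydef}
The Magnus embedding sends each generator $g$ of $\fF$ to $1 + X_g$ in a ring of noncommuting power series over $\Z_3$. Given $\gamma \in \fF$ and a word $w = w_1 \cdots w_n$ in the generators, the \emph{Milnor number} $[w; \gamma] \in \Z_3$ is the coefficient of $X_{w_1} \cdots X_{w_n}$ in the image of $\gamma$.
\end{mydef}

We use three standard properties. First, take $\kappa$ to be a homomorphism from $\fF$ to the principal units of a finite local $\Z_3$-algebra, and take $\psi$ to be a continuous map to a module satisfying $\psi(\gamma\gamma') = \psi(\gamma) + \kappa(\gamma)\psi(\gamma')$. Such a \emph{crossed homomorphism} may be prescribed freely on the generators, and
\begin{equation}
\label{eq:Fox}
\psi(\gamma) = \sum_{n \ge 1}\, \sum_{w = w_1 \cdots w_n} [w; \gamma] \cdot \prod_{i < n} (\kappa(w_i) - 1) \cdot \psi(w_n).
\end{equation}
With $[\sigma, \phi] = \sigma\phi\sigma^{-1}\phi^{-1}$, it satisfies
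\begin{equation}
\label{eq:relations}
\psi(\sigma^3) = (1 + \kappa(\sigma) + \kappa(\sigma)^2)\psi(\sigma), \qquad \psi([\sigma, \phi]) = (1 - \kappa(\phi))\psi(\sigma) + (\kappa(\sigma) - 1)\psi(\phi).
\end{equation}
Second, if $w$ consists of $n$ distinct odd generators, then
\begin{equation}
\label{eq:parity}
[w; \tau(\gamma)] = (-1)^n [w; \gamma].
\end{equation}
Third, for distinct generators $g, g'$, we have
\begin{equation}
\label{eq:shuffle}
[gg'; \gamma] + [g'g; \gamma] = [g; \gamma] \cdot [g'; \gamma].
\end{equation}

\subsection{Governing representations}
Individual Milnor numbers depend on our choices. Suitable alternating sums of them are Frobenius symbols, through the following version of Smith's governing expansions.

\begin{mydef}
\label{def:rho}
Take $m \ge 1$ to be odd. Choose $2m$ distinct primes $p_i^0, p_i^1$ in $\sP$, for $1 \le i \le m$, such that $c_{p_i^0}|_V = c_{p_i^1}|_V$. Put $y_i = y_{p_i^0} - y_{p_i^1}$. Choose an odd character $y$ of $G$ that is unramified at these $2m$ primes. Define
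\[
\cR = \FF_3[T_1, \dots, T_m]/(T_1^2, \dots, T_m^2), \qquad T = T_1 \cdots T_m, \qquad \kappa = \prod_{i \le m} (1 + y_iT_i).
\]
Take $\psi: \fF \to \cR$ to be the crossed homomorphism for $\kappa$ that agrees with $y$ on the generators. This gives a homomorphism $\rho = (\psi, \kappa): \fF \to \cR \rtimes \cR^\times$.
\end{mydef}

By \eqref{eq:Fox}, for $J \subseteq \{1, \dots, m\}$, the coefficient of $\prod_{i \in J} T_i$ in $\psi(\gamma)$ is
\begin{equation}
\label{eq:coefficient}
\sum_{\delta \in \{0,1\}^J} (-1)^{|\delta|} \sum_{w} \sum_{g \in \cG_\Sigma} y(g) \cdot [wg; \gamma],
\end{equation}
where $w$ runs over the orderings of the generators $g_{p_i^{\delta_i}}$ with $i \in J$.

\begin{lemma}
\label{lem:governing}
In this situation, suppose that
\begin{enumerate}
\item[(i)] $\kappa(\phi_\mfp) = 1$ whenever $\mfp$ lies over $S_0$ or $y$ is ramified at $\mfp$, and
\item[(ii)] $T_i \psi(\phi_\mfp) = 0$ whenever $\mfp$ lies over $p_i^0$ or $p_i^1$.
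\end{enumerate}
Then $\rho$ factors through $G$. It is unramified outside $S_0$, the $p_i^\delta$, and the primes where $y$ ramifies. Its field is Galois over $\Q$, and any element with image of the form $(cT, 1)$ is central in the Galois group of this field over $\Q$.
\end{lemma}

\begin{proof}
We check that both expressions in \eqref{eq:relations} vanish for each $\mfp$ over $\Sigma$. For $\mfp$ as in (i), we have $\kappa(\sigma_\mfp) = \kappa(\phi_\mfp) = 1$, using Proposition \ref{prop:presentation}(2). For $\mfp$ as in (ii), we have $\rho(\sigma_\mfp) = (0, 1 \pm T_i)$. For any other $\mfp$, we have $\rho(\sigma_\mfp) = 1$. This gives the first two claims.

Write $a \mapsto \overline{a}$ for the automorphism of $\cR$ that negates each $T_i$. Checking on generators, we find $\rho(\tau(\gamma)) = (-\overline{\psi(\gamma)}, \overline{\kappa(\gamma)})$. So $\tau$ preserves the kernel of $\rho$. Since $m$ is odd, it also fixes the elements $(cT, 1)$, and these commute with the image of $\rho$.
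\end{proof}

\subsection{Reciprocity}
We also need to know how $[g_{p'}g_q; \phi_p]$ varies with $q$. The answer is a form of R\'edei reciprocity; compare \cite{Ste} and \cite[Section 2]{KS}.

\begin{mydef}
Given an admissible prime $q$ and a prime $\mfQ$ of $\overline{\Q}$ over it, put $\mfq = \mfQ \cap F$. The restriction of $c_q$ to $U_\mfq$ is the cubic residue symbol at $\mfQ$ followed by some isomorphism $\iota_\mfQ: \mu_3 \to \FF_3$. Since $c_q$ is odd, an element $g \in G_\Q$ satisfies $\iota_{g\mfQ} = \iota_\mfQ$ exactly when it fixes $F^*$. Fix one isomorphism $\iota$. The $\mfQ$ with $\iota_\mfQ = \iota$ are then the primes over a single degree one prime of $F^*$, which we call $q^*$.
\end{mydef}

We say that a character is \emph{trivial at} a rational prime if it vanishes on all decomposition groups over that prime.

\begin{proposition}
\label{prop:reciprocity}
Choose distinct primes $p^0, p^1, p_1^0, p_1^1$ in $\sP$, where $p^0, p^1$ are both split or both inert, and where $c_{p_1^0}|_V = c_{p_1^1}|_V$. Put
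\[
b = p^0/p^1, \qquad y_1 = y_{p_1^0} - y_{p_1^1}, \qquad \Sigma_1 = S_0 \cup \{3, p^0, p^1, p_1^0, p_1^1\},
\]
and take $F_1/F$ to be the cubic extension cut out by $y_1$. Suppose that $b$ is a cube in $\Q_\ell$ for $\ell \in \Sigma_1 \setminus \{p^0, p^1\}$, and that $y_1$ is trivial at the primes of $S_0 \cup \{p^0, p^1\}$.

Then there is $a \in F_1^\times$ such that the normal closure $E^\vee/\Q$ of $F_1(\mu_3, \sqrt[3]{a})$ is unramified outside $d$ and $\Sigma_1$ and has the following property. Suppose $q, q' \in \sP \setminus \Sigma_1$ satisfy these conditions:
\begin{itemize}
\item $c_q|_V = c_{q'}|_V$, and $y_q - y_{q'}$ is trivial at the primes of $\Sigma_1$;
\item at both $q$ and $q'$, the number $b$ is a cube and $y_1$ is trivial;
\item $q^*$ and $q'^*$ have the same Frobenius class in $\Gal(E^\vee/F^*)$.
\end{itemize}
Then $\Delta(q) \equiv \Delta(q') \bmod 3$, where
\[
\Delta(q) = \sum_{\delta, \delta' \in \{0,1\}} (-1)^{\delta + \delta'} \big[g_{p_1^{\delta}}\, g_q;\, \phi_{p^{\delta'}}\big].
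\]
\end{proposition}

\begin{proof}
Take $\Gamma$ to be the Galois group of the maximal extension of $F$ unramified outside $\Sigma_1$ and $\infty$. By (S2) and the Kummer sequence, $H^2(\Gamma, \mu_3)$ injects into the sum of its localizations over $\Sigma_1$. Take $\beta$ to be a Kummer cocycle for $b$. At each prime over $\Sigma_1$, one of $\beta$ and $y_1$ has trivial class. So there is a cochain $\epsilon \in C^1(\Gamma, \mu_3)$ with coboundary $\beta \cup y_1$. On $G_{F_1}$, this cochain is a Kummer cocycle for some $a \in F_1^\times$. This defines $E^\vee$, and $\epsilon$ factors through $\Gal(E^\vee/F)$.

Now take $q \ne q'$ as in the statement and put $y = y_q - y_{q'}$. Lemma \ref{lem:governing} applies with $m = 1$. Writing $\psi = y + \psi_1T_1$, we get a cochain $\psi_1$ on $G$ with coboundary $-y_1 \cup y$. By \eqref{eq:coefficient} and \eqref{eq:parity}, it is invariant under $\tau$, and
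\[
\psi_1(\phi_{p^0}) - \psi_1(\phi_{p^1}) = \Delta(q) - \Delta(q').
\]
The cochain $\epsilon \cup y - \beta \cup \psi_1$ is a $2$-cocycle with values in $\mu_3$, so its local invariants add up to $0$. We calculate them as elements of $\FF_3$. All signs below depend only on the conventions of local class field theory.
\begin{itemize}
\item Outside $\Sigma_1 \cup \{q, q'\}$, all the cochains are unramified and the invariant is $0$.
\item Over $\Sigma_1 \setminus \{p^0, p^1\}$, we have $y = 0$, the cochain $\psi_1$ is a homomorphism, and $\beta$ is a coboundary. The invariant is $0$.
\item At $\mfp$ over $p^{\delta}$, we have $y = 0$ and $\psi_1$ is an unramified homomorphism. The invariant is $\pm(-1)^{\delta}\psi_1(\phi_\mfp)$. The sum over these primes is a nonzero multiple of $\Delta(q) - \Delta(q')$.
\item At $\mfq$ over $q$, we have $y_1 = 0$. So $\beta \cup \psi_1$ is a coboundary and $\epsilon$ is the Kummer cocycle of a local unit. For any $\mfQ$ over $\mfq$, the invariant is $\pm\iota_\mfQ(\epsilon(\Frob_F \mfQ))$. The same formula holds over $q'$ with the opposite sign.
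\end{itemize}
Choose $\mfQ$ over $q^*$ and $\mfQ'$ over $q'^*$ with the same Frobenius element in $\Gal(E^\vee/\Q)$. Their contributions cancel. If $q$ and $q'$ are split, so do the contributions of $g\mfQ$ and $g\mfQ'$ for a fixed $g \in G_\Q \setminus G_F$. The result follows.
\end{proof}

\section{Class groups of cubic fields}
\label{sec:class}
The cubic fields with quadratic resolvent $F$ correspond to the pairs $\pm\chi$ of nonzero odd characters. The field $K_\chi$ attached to $\chi$ has unit rank $u$, and it is totally ramified exactly at the primes under the ramified primes of $\chi$.

\subsection{The relation matrix}
We keep Setup \ref{setup}. Choose $S_0 \subseteq S \subseteq \Sigma$ and an odd character $\chi$ of $G_S$ that is ramified at every prime of $S$. We assume that $S \setminus S_0$ contains an inert prime $p_0$. Take $t$, $t_+$, and $t_-$ to be the number of all, split, and nonsplit primes in $S$.

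\begin{mydef}
Put $\OO = \Z_3[\omega]$ with $\omega^2 + \omega + 1 = 0$, and put $\lambda = \sqrt{-3} \in \OO$. Take $\mathcal{M}$ to be the free $\OO$-module on symbols $\partial g$ for $g \in \cG_S \setminus \{g_{p_0}\}$. Set $\partial g = 0$ for all other generators of $\fF$, and extend $\partial$ to a crossed homomorphism $\fF \to \mathcal{M}$ for $\kappa = \omega^\chi$. For $\mfp$ over $S$, define
\[
\ell_\mfp = \partial\phi_\mfp - \frac{\omega^{\chi(\phi_\mfp)} - 1}{\omega^{\chi(\sigma_\mfp)} - 1}\, \partial\sigma_\mfp \,\in\, \mathcal{M}.
\]
The \emph{relation matrix} $M$ of $\chi$ is the matrix over $\OO$ with rows $\ell_\mfp$.
\end{mydef}

This matrix has $t + t_+$ rows and $t + t_+ - u$ columns. Modulo $\lambda$, a column vector is a character $y$ of $G_S$ with $y(g_{p_0}) = 0$, and
\begin{equation}
\label{eq:Redei}
\ell_\mfp(y) = y(\phi_\mfp) - \chi(\phi_\mfp)\chi(\sigma_\mfp)^{-1} y(\sigma_\mfp).
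\end{equation}
We use this formula to define $\ell_\mfp(y)$ for every character of $G_S$. Note that $\ell_\mfp(\chi) = 0$.

We let $\tau$ act on $\OO$ by conjugation and on $\mathcal{M}$ semilinearly, so that $\tau(\partial\gamma) = \partial(\tau(\gamma))$. Then $\tau$ permutes the $\ell_\mfp$ in the same way as it permutes the $\mfp$.

\begin{lemma}
\label{lem:Alexander}
The group $\Cl(K_\chi)[3^\infty]$ is isomorphic to the even part of $\mathcal{M}/\sum_\mfp \OO\lambda\ell_\mfp$.
\end{lemma}

\begin{proof}
Take $L = FK_\chi$. For $\mfp$ over $S$, the group $D_\mfp$ cuts out the maximal unramified pro-$3$ extension of the completion of $L$. So $G_S$ is the Galois group over $F$ of the maximal unramified pro-$3$ extension of $L$, and the abelianization of $\ker\chi \subseteq G_S$ is $\Cl(L)[3^\infty]$.

The element $g = g_{p_0}$ has order $3$, so $G_S = \ker\chi \rtimes \langle g \rangle$. A crossed homomorphism from $G_S$ to an $\OO$-module that kills $g$ is therefore the same as an $\OO$-linear map from
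\[
C = \Cl(L)[3^\infty]/(1 + g + g^2).
\]
We get a presentation of $G_S$ by deleting the generators outside $\cG_S$ in Proposition \ref{prop:presentation}(3). By \eqref{eq:relations}, $\partial(\sigma_\mfp^3) = 0$ and $\partial[\sigma_\mfp, \phi_\mfp]$ is a unit times $\lambda\ell_\mfp$. Thus $C$ is the module in the statement, compatibly with $\tau$.

The image of $1 + g + g^2$ comes from $\Cl(F)$, so it is odd. The even part of $C$ is then the even part of $\Cl(L)[3^\infty]$. This is $\Cl(K_\chi)[3^\infty]$, as the fixed field of $\tau$ in $L$ is a conjugate of $K_\chi$.
\end{proof}

\subsection{Higher pairings}
\begin{mydef}
For $k \ge 1$, take $\cA_k$ to be the reduction mod $\lambda$ of the set of row vectors $\eta$ with $\eta M \equiv 0 \bmod \lambda^k$. Take $\cB_k$ to be the reduction mod $\lambda$ of the set of column vectors $\xi$ with $M\xi \equiv 0 \bmod \lambda^k$. Define
\[
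\langle\,\,,\,\rangle_k: \cA_k \times \cB_k \to \FF_3 \qquad\text{by}\qquad \langle \eta, \xi \rangle_k = \lambda^{-k}\eta M \xi \bmod \lambda.
\]
\end{mydef}

From the Smith normal form of $M$, the kernels of this pairing are $\cA_{k+1}$ and $\cB_{k+1}$, and $\dim \cA_k = \dim \cB_k + u$.

\begin{proposition}
\label{prop:ranks}
Suppose that $\cA_1$ is even and $\cB_1$ is odd. Then $\dim \Cl(K_\chi)[3] = t - u$ and $\dim \cB_1 = t_- - u$. For $j \ge 1$, we have
\[
\dim \cB_{2j} = \dim \cB_{2j+1} = \dim 3^j\Cl(K_\chi)/3^{j+1}\Cl(K_\chi).
\]
\end{proposition}

\begin{proof}
Replace each pair $\ell_\mfp, \ell_{\overline{\mfp}}$ by its sum and difference. This gives $t$ even and $t_+$ odd elements of $\mathcal{M}$. By assumption, the odd ones are independent mod $\lambda$, and $t_+$ of the even ones give a basis of the even part of $\mathcal{M}/\lambda$. Complete these $2t_+$ elements to a basis of $\mathcal{M}$ using $t_- - u$ odd vectors.

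The other $t_-$ rows are even, so their coefficients on these odd vectors lie in $\lambda\Z_3$. Hence $M$ is equivalent to the block sum of an identity matrix and $\lambda N$, where $N$ is a $t_- \times (t_- - u)$ matrix over $\Z_3$. Lemma \ref{lem:Alexander} gives
\[
\Cl(K_\chi)[3^\infty] \cong (\Z/3)^{t_+} \oplus \coker(3N),
\]
where $\coker$ denotes the quotient by the span of the rows. The proposition can now be read off from the elementary divisors of $N$.
\end{proof}

\section{Grids of cubic fields}
\label{sec:grids}

\begin{notat}
Fix positive integers $r_0$ and $k_0$, and fix $D$ sufficiently large in terms of them. Implicit constants, and the positive constant $c$, may depend on these choices. We let $H \to \infty$ and put
\[
\sL = \log\log H, \qquad M_0 = (\log H)^{100}, \qquad \theta = (\log H)^{-4}, \qquad Z_0 = \exp\big((\log H)^{1/100}\big).
\]
A \emph{short interval} is an interval $[Z_0(1 + \theta)^{j-1}, Z_0(1 + \theta)^j)$ with $j$ an integer satisfying $1 \le j \le \theta^{-1}(\log H)^{99/100}$. We write their union as $[Z_0, Z_1)$.
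\end{notat}

\subsection{Chebotarev outside a sparse set}
Our analytic input is the averaged Chebotarev theorem of Lemke Oliver and Smith.

\begin{theorem}[\cite{LOS}]
\label{thm:LOS}
Given $D$ and $\varepsilon > 0$, there are $B, c > 0$ and a set $\sE$ of Galois number fields of degree at most $D$ with the following properties. The number of $E \in \sE$ with $|\Disc E| \le X$ is $O(X^\varepsilon)$. If $E \ne \Q$ is Galois of degree at most $D$ and lies outside $\sE$, then every faithful irreducible complex character $\vartheta$ of $\Gal(E/\Q)$ satisfies
\[
\sum_{p \le Y} \vartheta(\Frob p) \ll Y\exp\big({-c}\sqrt{\log Y}\big) \qquad\text{for } Y \ge (\log|\Disc E|)^B.
\]
\end{theorem}

The zero-free half-planes recently announced for Hecke $L$-functions (see \cite{Liu}) would make the exceptional set unnecessary, but we do not use them. Since $|\Disc E| \ll \rad(E)^D$, we may fix $\sE$ so that
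\begin{equation}
\label{eq:sparse}
\#\{E \in \sE \,:\, \rad(E) \le X\} \ll X^{1/20}.
\end{equation}

\begin{mydef}
A positive integer $N$ is \emph{$X$-good} if $\gcd(N, \rad(E)) < \rad(E)^{1/4}$ for every $E \in \sE$ with $\rad(E) \ge X$. A number field $K$ is \emph{$X$-good} if $3\rad(K)$ is.
\end{mydef}

\begin{lemma}
\label{lem:Chebotarev}
Suppose $N \le 3H$ is $M_0$-good. Then, for every Galois field of degree at most $D$ that is unramified outside $N$, the Chebotarev density theorem holds with error $O(Y\exp(-c\sqrt{\log Y}))$ for all $Y \ge Z_0$.
\end{lemma}

\begin{proof}
Each nontrivial irreducible character is faithful on some subfield $E$. If $E \notin \sE$, we use Theorem \ref{thm:LOS}. Otherwise $\rad(E) < M_0$, so $|\Disc E| \le (\log Y)^{O(1)}$. We then use the effective Chebotarev theorem \cite{LO}, with the exceptional zero bounded by the theorems of Stark \cite{Sta} and Siegel.
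\end{proof}

\subsection{Good grids}
\begin{mydef}
\label{def:grid}
Choose $F$ with $r \le r_0$. Choose the data of Setup \ref{setup}, with $\sP$ the set of all admissible primes in $[Z_0, Z_1)$. Choose an inert prime $p_0 \in \sP$ and nonempty sets $X_1, \dots, X_n \subseteq \sP$. Each $X_i$ consists of all the admissible primes in some short interval with a given splitting type and a given value of $c_p|_V$. These intervals are distinct and do not contain $p_0$.

Finally, choose signs $\varepsilon_i \in \{\pm 1\}$ and an odd character $\chi_0$ of $G$ that kills $g_p$ for $p \in \sP \setminus \{p_0\}$. Given $x = (p_1, \dots, p_n)$ in $X = \prod_i X_i$, put
\[
\chi_x = \chi_0 + \sum_{i \le n} \varepsilon_i y_{p_i}, \qquad K_x = K_{\chi_x}, \qquad S(x) = S_0 \cup \{p_0, p_1, \dots, p_n\}.
\]
We call $X$ a \emph{good grid} if each $\chi_x$ is ramified at every prime of $S(x)$, each $K_x$ lies in $\sF_u(H)$, and the following hold.
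\begin{enumerate}
\item[(G1)] We have $|S_0| \le 0.05\sL$. The number $n_+$ of split indices $i \le n$ and the number $n_-$ of inert ones lie between $0.48\sL$ and $0.5\sL$.
\item[(G2)] The field $K_x$ is $M_0$-good for all but $|X|/\log H$ points $x$, and it is $Z_0$-good for all but $|X| \cdot Z_0^{-1/20}$ points.
\end{enumerate}
\end{mydef}

Each $X_i$ is cut out from its interval by a Frobenius condition in $F(\mu_3, \sqrt[3]{V})$. By (G2) and Lemma \ref{lem:Chebotarev}, it contains a proportion $\gg 1$ of the primes in this interval.

\begin{proposition}
\label{prop:grids}
Among the pairs $(F, \chi)$ with $K_\chi \in \sF_u(H)$, all but
\[
\big(O(3^{-r_0/2}) + o(1)\big) \cdot H\log H
\]
lie in a disjoint union of good grids. The constant in the $O$-term is absolute.
\end{proposition}

\begin{proof}
Take $c_3$ to be the restriction of $\chi$ to the local units over $3$, and take $f$ to be the product of the other rational primes where $\chi$ ramifies. There are $O(1)$ choices of $c_3$ for each $F$. Given $(F, c_3)$, the condition $\rad(K_\chi) \le H$ takes the form $f \le Y$ with $Y \asymp H/|d|$.

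\paragraph{Step 1: Small $Y$.}
By \cite[Theorem 1.3]{TT}, the number of cubic fields with $|\Disc K| \le X$ that are totally ramified at the primes dividing $f$ is $O(Xf^{-2} + X^{5/6}f^2)$. Our fields have $|\Disc K| \ll Hf$. Summing over $f \le H^{1/\sL}$ gives $o(H\log H)$, so we may assume $Y \ge H^{1/\sL}$.

\paragraph{Step 2: Large $r$.}
For $\alpha \in V$, take $a_\alpha$ to be the multiplicative function supported on squarefree products of admissible primes with $a_\alpha(p) = 2$ if $c_p(\alpha) = 0$ and $a_\alpha(p) = -1$ otherwise. By \eqref{eq:CFT} and orthogonality, the number of $\chi$ for a given $(F, c_3)$ is at most
\[
\sum_{\alpha \in V} |\mathcal{S}_\alpha| \qquad\text{with}\qquad \mathcal{S}_\alpha = \sum_{f \le Y} a_\alpha(f).
\]
For $\alpha \ne 1$ and $p \nmid 3d$, the number $a_\alpha(p)$ is the trace of Frobenius in the two-dimensional representation of the $S_3$-field $E_\alpha \subseteq F(\mu_3, \sqrt[3]{\alpha})$ containing $F^*$. Put $E_1 = F^*$. Then $\rad(E_\alpha) \asymp |d|$, and each field arises from $O(1)$ pairs $(F, \alpha)$. By \eqref{eq:sparse} and the bound $\mathcal{S}_\alpha \ll Y\log H$, the pairs with $E_\alpha \in \sE$ and $\rad(E_\alpha) \ge M_0$ contribute $o(H)$. For all other pairs, the primes are estimated as in Lemma \ref{lem:Chebotarev}.

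For these pairs with $\alpha \ne 1$, we have $\mathcal{S}_\alpha \ll Y(\log H)^{-10}$. Indeed, Rankin's trick handles the $f$ with no prime factor above $Z_0$, and for the remaining $f$ we sum first over the largest prime factor. The average of $|V|$ is bounded \cite{DH}, so these terms contribute $o(H)$.

For $\alpha = 1$, take $\Lambda_F$ to be the value at $1$ of the Dirichlet $L$-function of $F^*$. Given a set $\mathscr{Q}$ of admissible primes up to $Y$, write $\nu(f)$ for the number of prime factors of $f$ in $\mathscr{Q}$, and put $\overline{\nu} = \sum_{p \in \mathscr{Q}} 2/p$. The upper bound for nonnegative multiplicative functions \cite{HR} gives
\begin{equation}
\label{eq:HR}
\sum_{f \le Y} a_1(f) v^{\nu(f)} \ll Y\Lambda_F \cdot e^{(v - 1)\overline{\nu}} \qquad\text{for } \tfrac12 \le v \le 2,
\end{equation}
with an absolute constant once $H$ is large. In particular, $\mathcal{S}_1 \ll Y\Lambda_F$. The mean square of $\Lambda_F$ is bounded, and the proportion of $F$ with $r > r_0$ is $O(3^{-r_0})$ by \cite{DH}. By Cauchy--Schwarz, these $F$ contribute $O(3^{-r_0/2}H\log H)$. We now assume $r \le r_0$.

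\paragraph{Step 3: Fields that are not good.}
There are now $O(3^j)$ pairs $(F, \chi)$ for each value of $\rad(K_\chi)$ with $j$ prime factors. So the number of pairs with $N \mid 3\rad(K_\chi)$ is $O(H(\log H)^2N^{-1 + o(1)})$. By \eqref{eq:sparse}, the number for which $K_\chi$ is not $X$-good is then
\begin{equation}
\label{eq:not_good}
O\big(H(\log H)^2 \cdot X^{-1/10}\big).
\end{equation}
In particular, we may assume $F$ is $M_0$-good.

\paragraph{Step 4: The prime factors of $f$.}
Each $f$ comes from at most $3^{r_0}a_1(f)$ characters. Apply \eqref{eq:HR} with $v = 1 \pm \sL^{-1/3}$, and note that $\sum_F \Lambda_F/|d| \ll \log H$. For any bounded number of sets $\mathscr{Q}$ attached to each $F$, we may thus assume $|\nu(f) - \overline{\nu}| \le \sL^{3/4}$, at a cost of $o(H\log H)$ pairs. We use the following sets, estimating $\overline{\nu}$ with Lemma \ref{lem:Chebotarev} and Mertens' theorem.
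\begin{itemize}
\item The split primes in $\sP$, and the inert primes in $\sP$. For each, $\overline{\nu} = (0.49 + o(1))\sL$.
\item The admissible primes up to $Y$ outside $\sP$. Here $\overline{\nu} \le (0.04 + o(1))\sL$.
\item For each $\alpha \in V \setminus \{1\}$, the admissible $p \in [Z_1, Y]$ with $c_p(\alpha) \ne 0$. Here $\overline{\nu} \gg \sL$.
\item For each nonzero unramified character, the split admissible $p \in [Z_1, Y]$ at which it is not trivial. Again $\overline{\nu} \gg \sL$.
\end{itemize}
Take $S_0$ to be the set of totally ramified primes outside $\sP$. Then (S1), (S2), and (G1) hold. By the divisor bound, $O(\theta\sL H(\log H)^2)$ pairs have $f > Y(1 + \theta)^{-2\sL}$ or have two prime factors of $f$ in one short interval. We discard these too.

\paragraph{Step 5: The grids.}
Fix the choices of Section \ref{sec:Milnor} once for each $(F, c_3, S_0)$. Given a remaining $\chi$, take $p_0$ to be the least inert prime factor of $f$ in $\sP$, and take $p_1 < \dots < p_n$ to be the other prime factors in $\sP$. These determine the $X_i$, the $\varepsilon_i$, and $\chi_0$. By Proposition \ref{prop:presentation}(2), all the $\chi_x$ have the same ramification over $S_0$. They all have $f \le Y$. Two grids formed in this way are equal or disjoint. By \eqref{eq:not_good} and Markov's inequality, those that fail (G2) contain $o(H)$ points in total.
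\end{proof}

\section{Multilinear character sums}
\label{sec:sums}
For the rest of the paper, $X$ is a good grid. We identify the sets $\cG_{S(x)}$ for different $x$ by matching the generators with the same index $i$, and we do the same for the sets of primes over $S(x)$. We write $g_i, \phi_i$ for $g_{p_i}, \phi_{p_i}$. The value of $\chi_x$ on a generator is then independent of $x$. A Milnor number $[w; \phi_\mfp]$ or $[w; \sigma_\mfp]$ becomes a function on $X$, and it depends only on the coordinates that occur in $w$ or in $\mfp$.

\begin{mydef}
Take $k \le k_0$ to be even. The \emph{$k$-type} of $x \in X$ consists of
\begin{itemize}
\item the $[w; \sigma_\mfp]$ and $[w; \phi_\mfp]$ mod $3^k$, for $\mfp$ over $S(x)$ and $w$ a word in $\cG_{S(x)}$ of length less than $k$;
\item the class of each $p_i$ in $\Q_\ell^\times/\Q_\ell^{\times 3}$ for $\ell \in S(x) \cup \{3\}$, where we fix an embedding of this group in $\FF_3^2$ for every prime $\ell$;
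\item the restriction of each $y_{p_i}$ to the decomposition groups over $3$.
\end{itemize}
There are at most $\exp(O(\sL^k))$ types.

Given a set $I$ of indices, a function on a product space is an \emph{$I$-weight} if it is a product of functions of magnitude at most $1$, each of which is independent of some coordinate in $I$.
\end{mydef}

We write $e(a) = \exp(2\pi ia/3)$, and we write $\EE$ for an average.

\begin{theorem}
\label{thm:multilinear}
Take $I = \{i_0, i_1, \dots, i_m\}$ to be a set of $m + 1$ indices. Suppose $k$ and $\Omega: X \to \FF_3$ are of one of the following two forms.
\begin{enumerate}
\item[(a)] We have $k = m = 2$ and, for some $a_0, a_1, a_2 \in \FF_3$ with $a_0 \ne 0$,
\[
\Omega = a_0[g_{i_1}g_{i_2}; \phi_{i_0}] + a_1[g_{i_2}g_{i_0}; \phi_{i_1}] + a_2[g_{i_1}g_{i_0}; \phi_{i_2}].
\]
\item[(b)] The integer $k$ is even with $4 \le k \le k_0$, we have $m = k - 1$, all indices in $I$ are inert, and
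\[
\Omega = \sum_{w}\sum_{g} \xi(g) \cdot [wg; \phi_{i_0}].
\]
Here $w$ runs over the orderings of $g_{i_1}, \dots, g_{i_m}$, and $\xi$ is a nonzero $\FF_3$-valued function on the odd elements of $\cG_{S(x)}$ with $\xi(g_i) = 0$ for $i \in I$.
\end{enumerate}
Then every $I$-weight $W$ supported on a single $k$-type satisfies
\[
\EE_{x \in X}\, W(x)\, e(\Omega(x)) \ll \exp\big({-c}(\log H)^{1/200}\big).
\]
\end{theorem}

We prove this in the next two subsections. Until the final step, the coordinates outside $I$ are fixed.

\subsection{Differencing over a cube}
Write $q$ for the coordinate at $i_0$. A \emph{cube} $C$ is a choice of $(p_j^0, p_j^1) \in X_{i_j}^2$ for each $1 \le j \le m$. It is \emph{nondegenerate} if $p_j^0 \ne p_j^1$ for all $j$. A cube and a prime $q$ give points $x_\delta \in X$ for $\delta \in \{0,1\}^m$. We call $q$ \emph{compatible} with $C$ if all of these points have the type on which $W$ is supported. Put
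\[
\Omega_C(q) = \sum_\delta (-1)^{|\delta|}\Omega(x_\delta).
\]
We attach a representation $\rho_C$ to each nondegenerate cube using Definition \ref{def:rho}. In case (a), we use the single pair $(p_1^0, p_1^1)$ and the character $y = y_{p_2^0} - y_{p_2^1}$. In case (b), we use all $m$ pairs, and $y$ is the character that equals $\xi$ on its domain and is zero on the other generators.

\begin{lemma}
\label{lem:Frobenian}
Suppose $C$ is nondegenerate and has a compatible prime. Then $\rho_C$ satisfies the hypotheses of Lemma \ref{lem:governing}. Furthermore, there is a Galois field $E_C^\vee \supseteq F(\mu_3)$ and a class function $\Phi^\vee$ on $\Gal(E_C^\vee/F^*)$ of magnitude at most $1$ such that
\[
e(\Omega_C(q)) = \Phi_C(\Frob q^*) \qquad\text{for all compatible } q.
\]
Here, for some fixed $a \ne 0$,
\[
\Phi_C(g) = \begin{cases} e(as) \cdot \Phi^\vee(g) &\text{if } \rho_C(g^2) = (sT, 1) \text{ with } s \in \FF_3, \\ 0 &\text{otherwise.} \end{cases}
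\]
In case (a), $E_C^\vee$ is the compositum of two fields from Proposition \ref{prop:reciprocity}. In case (b), it is $F(\mu_3)$.
\end{lemma}

\begin{proof}
Every entry of the type takes one value on all the $x_\delta$. So its alternating sum over any nonempty set of directions is zero.

In case (b), this gives $\kappa(\phi_\mfp) = 1$ at the primes over $S(x)$ that are not indexed by $I$, and (i) follows. For $\mfp$ over $p_j^\delta$, we need \eqref{eq:coefficient} to vanish at $\phi_\mfp$ whenever $j \notin J$. If $J$ is empty, this holds because $y$ is odd and $\phi_\mfp$ is even. Otherwise it is an alternating sum of entries of the type, as the words have length at most $k - 1$. This gives (ii). The same argument shows that, for compatible $q$,
\[
\rho_C(\phi_q) = (\Omega_C(q) \cdot T,\, 1).
\]
Since $q$ is inert, $\phi_q$ is the square of a Frobenius element over $\Q$. So we may take $a = 1$ and $\Phi^\vee = 1$.

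In case (a), conditions (i) and (ii) involve only words of length one, so they hold for the same reason. For compatible $q$, we again get $\rho_C(\phi_q) = (sT, 1)$, and the first term of $\Omega$ contributes $a_0s$ to $\Omega_C(q)$. We take $a = a_0$ if $i_0$ is inert and $a = -a_0$ if it is split.

The other two terms contribute multiples of sums $\Delta(q)$ as in Proposition \ref{prop:reciprocity}. By the definition of a type and Proposition \ref{prop:presentation}(2), the local hypotheses of that proposition hold for $C$ and for any two compatible primes $q, q'$. On compatible primes, these contributions are therefore determined by the Frobenius class of $q^*$ in $\Gal(E_C^\vee/F^*)$. This defines $\Phi^\vee$ on the classes that occur, and we extend it by zero.
\end{proof}

We put $\Phi_C = 1$ if $C$ is degenerate, and $\Phi_C = 0$ if it is nondegenerate with no compatible prime. The identity $e(\Omega_C(q)) = \Phi_C(\Frob q^*)$ then holds for every cube and every compatible $q$.

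\subsection{The proof of Theorem \ref{thm:multilinear}}
Take $\mathcal{T}$ to be the average of $W \cdot e(\Omega)$ over the coordinates in $I$. Applying Cauchy--Schwarz once for each of $i_1, \dots, i_m$ gives
\[
|\mathcal{T}|^{2^m} \le \EE_{q, C}\, W'(q, C) \cdot \Phi_C(\Frob q^*),
\]
where $W'$ is the product of the $W(x_\delta)$, with the factors for odd $|\delta|$ conjugated. This is again a weight, now in the $m + 1$ variables $q$ and $(p_j^0, p_j^1)$.

Take $\mathscr{Q}^*$ to be the set of all primes of $F^*$ over the admissible primes in the short interval containing $X_{i_0}$. Then $|\mathscr{Q}^*| \asymp |X_{i_0}|$, and we extend $W'$ to $\mathscr{Q}^*$ by zero. Another $m + 1$ applications of Cauchy--Schwarz remove $W'$, as in the usual box norm inequality, and leave
\begin{equation}
\label{eq:box}
|\mathcal{T}|^{2^{2m+1}} \ll \EE_{C, C'} \left| \EE_{\mfq \in \mathscr{Q}^*}\, \Psi(\Frob \mfq) \right|^2.
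\end{equation}
Here $\Psi$ is the product of the $\Phi_{C''}$, or their conjugates, over the $2^m$ cubes $C''$ that agree with either $C$ or $C'$ at each index. The $O(\log H)$ ramified primes in $\mathscr{Q}^*$ are negligible.

Suppose the $4m$ primes of $C$ and $C'$ are distinct and $\Psi \ne 0$. Take $E$ to be the compositum of all the $E_{C''}^\vee$ and the fields of the $\rho_{C''}$. It is Galois over $\Q$ of degree at most $D$. We will find a central element $z$ of $\Gal(E/\Q)$, lying in the normal subgroup generated by inertia at $p_1^0$, such that
\begin{equation}
\label{eq:oscillate}
\Psi(gz) = e(\pm 1) \cdot \Psi(g) \qquad\text{for all } g \in \Gal(E/F^*).
\end{equation}
Choose inertia elements $s_j \in G_F$ that lift $\sigma_{p_j^0}$. In case (a), put $z_0 = [s_1, s_2]$. In case (b), choose $s \in G_F$ lifting a generator on which $\xi$ is nonzero, and put $z_0 = [s_1, [s_2, \dots, [s_m, s] \cdots ]]$. In both cases $\rho_C(z_0) = (\pm T, 1)$. For $C'' \ne C$ we have $\rho_{C''}(z_0) = 1$, since $\rho_{C''}$ is unramified at some $p_j^0$.

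Now put $z = z_0 \cdot hz_0h^{-1}$, with $h$ as in Remark \ref{rmk:h}. The commutator $z_0$ fixes every abelian extension of $F$, so that remark shows that $z$ is trivial on each $E_{C''}^\vee$. It acts as $z_0^2$ on the field of each $\rho_{C''}$. So $z$ is central by Lemma \ref{lem:governing}, and \eqref{eq:oscillate} follows from Lemma \ref{lem:Frobenian}.

The sum of $\Psi$ over $\mathscr{Q}^*$ is the sum of its induction to $\Gal(E/\Q)$ over the rational primes in the short interval. By \eqref{eq:oscillate}, this induction is a bounded linear combination of irreducible characters whose kernels do not contain $z$. Each of them is faithful on a subfield $E'$ of $E$ that is ramified at $p_1^0$. In particular, $\rad(E') \ge Z_0$.

We finally average over $C$, $C'$, and the coordinates outside $I$. Adding a random coordinate at $i_0$, the vertices $\delta = (0, \dots, 0)$ and $\delta = (1, \dots, 1)$ of $C$ and $C'$ give four points of $X$, each uniformly distributed. By (G2), with probability $1 - O(Z_0^{-1/20})$, the $4m$ primes are distinct and the four corresponding cubic fields are $Z_0$-good. Every prime ramified in $E'$ is $3$ or ramifies in one of these four fields. So one of them has $\gcd(3\rad(K_x), \rad(E')) \ge \rad(E')^{1/4}$, which forces $E' \notin \sE$. Theorem \ref{thm:LOS} then bounds the inner average in \eqref{eq:box} by
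\[
O\big(\theta^{-1}\log H \cdot \exp\big({-c}\sqrt{\log Z_0}\big)\big).
\]
The theorem follows from H\"older's inequality. \qed

\section{The distribution of \texorpdfstring{$3$}{3}-class groups}
\label{sec:final}

\begin{theorem}
\label{thm:grid}
Take $A$ to be a finite abelian group killed by $3^{j-1}$, where $2j \le k_0$. Uniformly over good grids $X$, the field $K_x$ satisfies \eqref{eq:rank} for $(1 - o(1))|X|$ points $x$, and it satisfies $3\Cl(K_x)[3^\infty] \cong A$ for $(P_u(A) + o(1))|X|$ points.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thm:grid} implies Theorem \ref{thm:main}]
Each noncyclic field in $\sF_u(H)$ comes from two pairs $(F, \chi)$. By Theorem \ref{thm:ST} and Proposition \ref{prop:grids}, the two proportions in Theorem \ref{thm:main} are within $O(3^{-r_0/2}) + o(1)$ of their claimed limits. We let $H \to \infty$ and then let $r_0 \to \infty$.
\end{proof}

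Below, probabilities refer to a uniformly random point of $X$, and all indices lie in $\{1, \dots, n\}$.

\subsection{The R\'edei matrix}
Given a vector $\eta = (\eta_\mfp)$ over $\FF_3$, indexed by the primes over $S(x)$, and a character $y$ of $G_{S(x)}$, write $\eta(y) = \sum_\mfp \eta_\mfp\ell_\mfp(y)$.

\begin{mydef}
We call $x \in X$ \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] For each nonzero even $y$, there are at least three indices $i$ with $\ell_\mfp(y) \ne 0$ for $\mfp \mid p_i$.
\item[(R2)] For each nonzero odd $\eta$ and any indices $i, j$, some $y$ that is unramified at $p_0, p_i, p_j$ has $\eta(y) \ne 0$.
\item[(R3)] No nonzero even element of $\cA_1$ is supported over $S_0 \cup \{p_0\}$.
\item[(R4)] Each nonzero odd $y$ killed by all $\ell_\mfp$ is ramified at two or more of $p_1, \dots, p_n$.
\end{enumerate}
\end{mydef}

Regularity depends only on the $2$-type. By (R1) and (R2), Proposition \ref{prop:ranks} applies at every regular point.

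\begin{lemma}
\label{lem:regular}
A point of $X$ is regular with probability $1 - o(1)$.
\end{lemma}

\begin{proof}
We bound the expected number of counterexamples to each condition, specifying a character by its values on the generators. For each candidate we choose a set $U$ of indices outside its support and fix the other coordinates. By (G2), we may assume these extend to a point where $K_x$ is $M_0$-good. Then Lemma \ref{lem:Chebotarev} applies to all fields used below. We will show that a counterexample forces one of $O(1)$ systems of conditions on the $p_l$ with $l \in U$, where each $p_l$ satisfies its condition with probability $\frac13 + o(1)$.

For (R1), choose $y$ and two exceptional indices, and take $U$ to be the other indices where $y$ is unramified. By \eqref{eq:Redei}, each $p_l$ must split in the cyclic cubic extension of $\Q$ attached to $y$. By Remark \ref{rmk:h}, this has probability $\frac13 + o(1)$. There is one even generator for each split prime, so the expected number of counterexamples is at most
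\begin{equation}
\label{eq:first_moment}
e^{o(\sL)} \cdot 3^{|S_0|} \cdot \left(2 + \tfrac13\right)^{n_+} \cdot \left(\tfrac13\right)^{n_-}.
\end{equation}
This is $o(1)$ by (G1), since $3^{0.05} \cdot (7/3)^{0.5} \cdot 3^{-0.48} < 1$.

For (R2), choose $\eta$, $i$, and $j$, and take $U$ to be the other indices outside the support of $\eta$. Put $\mfa = \prod \mfp^{\eta_\mfp}$. If this is a counterexample, every character unramified outside the $p_l$ kills $\mfa$. So $\mfa$ is a cube in the ray class group modulo their product. Taking odd parts, we find an odd class $\alpha \in F^\times/F^{\times 3}$ that is a cube at each $p_l$, with $(\alpha)\mfa^{-1}$ the cube of an ideal. Given $\mfa$, there are at most $|V|$ choices for $\alpha$, and none lies in $V$. By Kummer theory, each is a cube at $p_l$ with probability $\frac13 + o(1)$. We again get \eqref{eq:first_moment}.

For (R3), the norm of $\prod \mfp^{\eta_\mfp}$ is a rational number $b$ that is not a cube. Testing $\eta$ on the cubic Dirichlet character of conductor $p_l$ shows that $b$ is a cube mod $p_l$ for each split index $l$. As $b$ is even, it is independent of $V$, so this has probability $\frac13 + o(1)$.

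For (R4), choose an odd $y$ that is ramified at no more than one of $p_1, \dots, p_n$. It must be trivial at $p_l$ for every other split index $l$, which has probability $\frac13 + o(1)$ by Remark \ref{rmk:h}.

In these last two cases, the expected number of counterexamples is at most $e^{o(\sL)} \cdot 3^{|S_0| - n_+}$, which is also $o(1)$.
\end{proof}

\subsection{Equidistribution of the pairings}
An inert index $i$ defines a linear form $\eta \mapsto \eta_{p_i}$ on $\cA_1$ and a linear form $y \mapsto y(g_i)$ on $\cB_1$.

\begin{mydef}
A regular point is \emph{generic} if every pair consisting of a linear form on $\cA_2$ and a linear form on $\cB_2$ comes from at least $k_0$ inert indices.
\end{mydef}

By \eqref{eq:Fox}, the $k$-type of $x$ determines $M$ mod $\lambda^{k-1}$. So it determines $\cA_{k-1}$ and $\cB_{k-1}$. If $k \ge 4$, it also determines whether $x$ is generic.

\begin{proposition}
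\label{prop:equidistribution}
Take $k \le k_0$ to be even, and take $X' \subseteq X$ to be the set of points of a given $k$-type. Suppose these points are regular, and suppose they are generic if $k \ge 4$. Then, for every nonzero $\Theta \in \cA_{k-1} \otimes \cB_{k-1}$,
\[
\sum_{x \in X'} e\big(\langle \Theta \rangle_{k-1}\big) \ll |X| \cdot \exp\big({-c}(\log H)^{1/200}\big),
\]
where $\langle \Theta \rangle_{k-1}$ is the value on $\Theta$ of the pairing attached to $\chi_x$.
\end{proposition}

\begin{proof}
Choose bases of $\cA_{k-1}$ and $\cB_{k-1}$, and choose lifts that kill $M$ mod $\lambda^{k-1}$ and do not depend on $x \in X'$. These lift $\Theta$ to a matrix $(\Theta_{\mfp, g})$ over $\OO$ satisfying
\[
\sum_{\mfp, g} \Theta_{\mfp, g}M_{\mfp, g} \equiv \lambda^{k-1}\langle \Theta \rangle_{k-1} \bmod \lambda^k.
\]
Expand the left side using \eqref{eq:Fox}. It becomes a sum of terms
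\begin{equation}
\label{eq:term}
\text{constant} \cdot \lambda^{s-1} \cdot \Theta_{\mfp, w_s} \cdot [w_1 \cdots w_s; \gamma] \qquad\text{with } s \le k \text{ and } \gamma \in \{\phi_\mfp, \sigma_\mfp\},
\end{equation}
where the constant lies in $\OO$ and is independent of $x \in X'$. It vanishes unless $w_1, \dots, w_{s-1}$ are odd.

Extend $\lambda^{k-1}a \mapsto e(a)$ to an additive character of $\OO/\lambda^k$. This writes the summand as a product over the terms \eqref{eq:term}. Given a set $I$ of indices, the terms that omit some coordinate in $I$ contribute an $I$-weight. We will choose $I$ so that the indicator function of $X'$ is an $I$-weight and the remaining terms give a function $\Omega$ as in Theorem \ref{thm:multilinear}.

\paragraph{Case I: $k = 2$.}
By (R3), there is an index $i_0$ where the row of $\Theta$ is a nonzero element $y \in \cB_1$. If $\varepsilon_iy(g_i)$ took a single value $a$ for all $i \ne i_0$, the character $y - a\chi_x$ would contradict (R4). Here we use that $y(g_{p_0}) = 0 \ne \chi_x(g_{p_0})$, so this character is nonzero. We may thus choose $i_1, i_2 \ne i_0$ with $\varepsilon_{i_1}y(g_{i_1}) \ne \varepsilon_{i_2}y(g_{i_2})$. Put $I = \{i_0, i_1, i_2\}$.

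Each entry of the $2$-type involves at most two coordinates, so the indicator of $X'$ is an $I$-weight. A term that involves all of $I$ is a multiple of $\lambda[g_ig_j; \phi_\mfp]$ with $\mfp \mid p_l$ and $\{i, j, l\} = I$. By \eqref{eq:parity}, conjugate primes $\mfp$ contribute equally. By \eqref{eq:shuffle}, these terms add up to a constant plus a function of the form (a). Its coefficient $a_0$ is a nonzero multiple of $\varepsilon_{i_1}y(g_{i_2}) - \varepsilon_{i_2}y(g_{i_1})$, so it is not zero.

\paragraph{Case II: $k \ge 4$.}
Choose a linear form on $\cA_{k-1}$ that contracts $\Theta$ to a nonzero $\xi \in \cB_{k-1}$. As the points are generic, some inert index $i_0$ gives this form on $\cA_{k-1}$ and the zero form on $\cB_{k-1}$. There are also $k - 1$ inert indices $i_1, \dots, i_{k-1}$ that give zero on both spaces. Take $I$ to be the set of these $k$ indices. Modulo $\lambda$, the columns of $\Theta$ at $I$ vanish, its rows at $I \setminus \{i_0\}$ vanish, and its row at $i_0$ is $\xi$.

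Suppose a Milnor number of length less than $k$ involves all of $I$. It is then taken at $\sigma_{p_i} = g_i$ or at $\phi_i$ for some $i \in I$, and its word is an ordering of the other $k - 1$ generators. It vanishes in the first case trivially, and in the second by \eqref{eq:parity}. So the indicator of $X'$ is an $I$-weight, and we need only consider the terms \eqref{eq:term} with $s = k$ and $\Theta_{\mfp, w_s}$ a unit.

For such a term, $w_s$ is not indexed by $I$. If the term involves all of $I$, then $\mfp$ must be indexed by $I$, so it lies over $p_{i_0}$. The word $w_1 \cdots w_{k-1}$ is then an ordering of $g_{i_1}, \dots, g_{i_{k-1}}$. All these terms have the same unit constant, so they give a function of the form (b) for $\pm\xi$.

\medskip
In both cases, Theorem \ref{thm:multilinear} finishes the proof.
\end{proof}

The number of pairs $(X', \Theta)$ is $\exp(\sL^{O(1)})$, so the sum of all the errors in Proposition \ref{prop:equidistribution} is $o(|X|)$. Fourier inversion now gives the following statement:
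\begin{equation}
\label{eq:uniform}
\parbox{0.85\textwidth}{After changing the pairings at $o(|X|)$ points and ignoring rounding, $\langle\,\,,\,\rangle_{k-1}$ is uniformly distributed among all bilinear pairings on each type to which the proposition applies.}
\end{equation}
That is, the joint law of the type and the pairing is within $o(1)$ in total variation of the conditionally uniform law.

\begin{lemma}
\label{lem:generic}
A point of $X$ is generic with probability $1 - o(1)$.
\end{lemma}

\begin{proof}
Take $x$ to be regular, and take $i \ne j$ to be inert indices. Their forms on $\cA_1$ are linearly independent. Otherwise some nonzero even vector supported at $p_i, p_j$ would lie in the column space of $M$ mod $\lambda$, contradicting (R1). Their forms on $\cB_1$ are also independent. Otherwise some nonzero odd $\eta$ would have $\eta M$ supported at $g_i, g_j$ mod $\lambda$, contradicting (R2).

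By Lemma \ref{lem:regular} and \eqref{eq:uniform}, we may fix a regular $2$-type and take $\langle\,\,,\,\rangle_1$ to be uniformly random. The expected size of $\cB_2$ is then bounded, so we may condition on a bounded value $s$ of $\dim \cB_2$. By symmetry, $\cA_2$ and $\cB_2$ are then independent uniform subspaces of $\cA_1$ and $\cB_1$. Up to an error $o(1)$, we may take them to be spanned by $s + u$ and $s$ independent uniform vectors.

Each inert index now gives an element of $\FF_3^{2s+u}$, by evaluating its forms on these vectors. By the first paragraph, these $n_-$ elements are uniform and pairwise independent. By Chebyshev's inequality, with probability $1 - o(1)$ every value occurs at least $k_0$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grid}]
The claim about \eqref{eq:rank} follows from Lemma \ref{lem:regular} and Proposition \ref{prop:ranks}.

Consider the Markov chain that sends $s$ to the dimension of the right kernel of a uniform $(s + u) \times s$ matrix over $\FF_3$. For $k \ge 4$, the $k$-type determines all earlier pairings. So Proposition \ref{prop:ranks}, Lemma \ref{lem:generic}, and \eqref{eq:uniform} for $k = 2, 4, \dots, 2j$ show that the sequence
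\[
\dim 3^i\Cl(K_x)/3^{i+1}\Cl(K_x) \qquad (1 \le i \le j)
\]
is distributed, up to $o(1)$, as the first $j$ steps of this chain started at $t_- - u$. The number $t_-$ is constant on $X$, and it tends to infinity by (G1).

Take $B$ to be the cokernel of a Haar random $t_- \times (t_- - u)$ matrix over $\Z_3$. Gaussian elimination shows that the same chain describes the sequence $\dim 3^{i-1}B/3^iB$. Since $3^{j-1}A = 0$, the first $j$ terms of these sequences decide whether $3\Cl(K_x)[3^\infty]$ and $B$, respectively, are isomorphic to $A$. Finally, the probability that $B \cong A$ tends to $P_u(A)$ as $t_- \to \infty$ \cite{FW, Wood19}.
\end{proof}

\end{document}
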